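\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\bu}{\mathbf u}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title{The Exact Stability Threshold for Compressible Current-Vortex Sheets in Three-Dimensional Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Compressible current-vortex sheets in three-dimensional ideal magnetohydrodynamics are known to exist locally in time when the velocity jump lies in an open parallelogram determined by the two cusp velocities. This condition comes from a particular symmetrization of the equations and has been known only to be sufficient. We prove that it is necessary, for every analytic pressure law. Near any planar sheet that violates it, we construct exact smooth solutions that start arbitrarily close to that sheet in any $C^s$ norm, and whose fronts become arbitrarily large in $H^r$, for any given $r>5/2$, in an arbitrarily short time. We also show that planar sheets with non-collinear fields have no growing normal modes when the jump lies in a neighborhood of the closed parallelogram. Thus the nonlinear threshold is strictly below the Kelvin-Helmholtz threshold. The instability is caused by slow magnetosonic waves, which are amplified by reflection at the sheet and returned to it by an arbitrarily weak shear.
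\end{abstract}
\maketitle

\section{Introduction}

We study which planar current-vortex sheets are nonlinearly stable in three-dimensional compressible magnetohydrodynamics (MHD). Away from discontinuities, the flow obeys
\begin{equation}\label{mhd}
\begin{cases}
(\partial_t+v\cdot\nabla)p+\rho c^2\nabla\cdot v=0,\\
\rho(\partial_t+v\cdot\nabla)v-(H\cdot\nabla)H+\nabla q=0,\\
(\partial_t+v\cdot\nabla)H-(H\cdot\nabla)v+H\,\nabla\cdot v=0,\\
(\partial_t+v\cdot\nabla)S=0,\qquad \nabla\cdot H=0.
\end{cases}
\end{equation}
The unknown $U=(p,v,H,S)$ consists of the pressure, velocity, magnetic field, and entropy, and $q=p+\frac12|H|^2$ is the total pressure. The density $\rho>0$ is determined by a pressure law $p=p(\rho,S)$ with $c^2=p_\rho>0$. We assume that this law is smooth, and real analytic in $\rho$, as it is for polytropic gases.

A current-vortex sheet is a discontinuity that is crossed neither by the fluid nor by the magnetic field. Trakhinin \cite{T05} found a second symmetrization of \eqref{mhd} that makes the boundary conditions dissipative, provided that the two magnetic fields are not collinear and the velocity jump satisfies condition \eqref{stab} below. With this symmetrization and a Nash-Moser iteration, Chen-Wang \cite{CW} and Trakhinin \cite{T09} proved local existence. Zhang \cite{Z1,Z2} later treated surface tension and obtained nonlinear energy estimates, using the same upper bound on the jump when the surface tension vanishes. For two-dimensional flows, see Wang-Yu \cite{WY} and Morando-Secchi-Trebeschi-Yuan \cite{MSTY}.

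For incompressible fluids, the analogue of \eqref{stab} was used by Coulombel-Morando-Secchi-Trebeschi \cite{CMST}, and it is not optimal. Sun-Wang-Zhang \cite{SWZ} proved well-posedness in the larger region given by Syrovatskij's normal mode analysis; see also Liu-Xin \cite{LX}. One may therefore expect the compressible theory to extend to the interior of the set of planar sheets without growing modes. No necessary and sufficient condition has been available in the compressible case (cf.\ the introduction of \cite{Z2}).

Our purpose is to show that no such extension exists: the nonlinear problem is ill-posed near every planar sheet that violates \eqref{stab}. This includes an open set of velocity jumps for which the planar sheet has no growing modes. It also includes, for every finite sound speed, all the states covered by \cite{SWZ} but not by \cite{CMST}.

The mechanism is as follows. Beyond the threshold \eqref{stab}, a forward slow wave on one side can travel at the same speed as a backward slow wave on the other. At one such speed the reflection coefficient of the sheet is infinite. A weak shear bends the reflected wave back to the sheet after a time $T_b$, and this produces modes of wave number $k$ with growth rate of order $T_b^{-1}\log k$. By choosing the direction of propagation, we make both the shear and $T_b$ arbitrarily small. We then estimate the resolvent at all harmonics of such a mode and sum the resulting series to an exact solution.

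Several ingredients have a history. Over-reflection at a vortex sheet goes back to Miles \cite{Mi} and Ribner \cite{Ri}; see McKenzie \cite{Mc} and Acheson \cite{Ac} for MHD, and Gill \cite{Gi} for instability through repeated reflection. That a loss of derivatives at each reflection gives logarithmic growth rates is illustrated, for model problems between two walls, by Kreiss-Ortiz-Petersson \cite{KOP}. Expansions in powers of a growing mode are used in Duchon-Robert \cite{DR}, Caflisch-Orellana \cite{CO}, Grenier \cite{Gr}, and M\'etivier \cite{Me}.

In Section 2, we state the results and pass to a fixed domain. In Sections 3--4, we choose the sheared background, construct the growing modes, and prove the resolvent estimates. In Sections 5--6, we construct the exact solutions and prove the main theorem. Section 7 treats the normal modes of planar sheets. Section 8 contains the proofs of two lemmas used in Section 4.

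\section{Current-Vortex Sheets and Main Theorem}

Let $\T=\R/2\pi\mathbb Z$, fix $1\le L\le\infty$, and let $\Omega=(-L,L)\times\T^2$, with points $(x_1,x')$. A current-vortex sheet consists of a front $\Gamma=\{x_1=\psi(t,x')\}$ and solutions $U^\pm$ of \eqref{mhd} in $\{\pm(x_1-\psi)>0\}$, smooth up to the boundary, such that
\begin{equation}\label{rh}
\psi_t=v_N^\pm,\qquad H_N^\pm=0,\qquad [q]=0\qquad\text{on }\Gamma.
\end{equation}
Here $v_N=v_1-\psi_{x_2}v_2-\psi_{x_3}v_3$, the quantity $H_N$ is defined likewise, and $[q]=q^+-q^-$. If $L<\infty$, we also require $v_1=H_1=0$ at $x_1=\pm L$. The sheet is \emph{planar} if $\psi=0$ and $U^\pm$ are constant.

For a constant state, set
$$
b=\frac{H}{\sqrt\rho},\qquad c_M^2=c^2+|b|^2,\qquad b_T=\frac{c}{c_M}\,b.
$$
The vector $b_T$ is the cusp velocity. For a planar sheet, let $\Pi\subset\R^2$ be the interior of the set $\{\ell^+b_T^+-\ell^-b_T^-:|\ell^\pm|\le1\}$. It is empty if $H^\pm$ are collinear. The stability condition is
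\begin{equation}\label{stab}
[v]\in\Pi .
\end{equation}
In the notation of \cite{CW}, it says that $H^\pm$ are not collinear and that $[v]=\lambda^+H^+-\lambda^-H^-$ with
$(\lambda^\pm)^2<(c^\pm)^2/(\rho^\pm(c^\pm)^2+|H^\pm|^2)$.

If \eqref{stab} holds, every sufficiently small, smooth, compactly supported, and compatible perturbation on $\R^3$ gives a local solution (\cite[Theorem 2.1]{CW} and \cite{T09}). In the slab with $10<L<\infty$, and for $[v]$ parallel to neither field, the estimates of \cite{Z2} bound $\psi$ in $H^{17/2}(\T^2)$ on a time interval that is uniform near the planar sheet. We do not use these results. Our main theorem is their converse.

\begin{theorem}[Main Theorem]\label{main}
Let $\bar U^\pm$ be any planar current-vortex sheet that violates \eqref{stab}. For all $r>5/2$, $s\in\mathbb N$, $T>0$, and $\varepsilon>0$, there is a $C^\infty$ current-vortex sheet $(U^\pm,\psi)$ on $[0,T]\times\Omega$ such that
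\begin{gather}
\|U^\pm(0)-\bar U^\pm\|_{C^s}+\|\psi(0)\|_{C^s}\le\varepsilon,\label{m1}\\
\sup_{0\le t\le T}\big(\|U^\pm(t)-\bar U^\pm\|_{C^1}+\|\psi(t)\|_{C^2}\big)\le\varepsilon,\label{m2}\\
\|\psi(T)\|_{H^r(\T^2)}\ge 1/\varepsilon.\label{m3}
\end{gather}
\end{theorem}

The data are compatible to all orders, since they come from smooth solutions. For $L<\infty$ they are also small in $H^s$. Thus no bound of the front in terms of the data can hold near $\bar U^\pm$, whatever loss of derivatives is allowed. Normal mode analysis of planar sheets does not detect this threshold:

\begin{theorem}\label{planar}
Fix the densities, entropies, and non-collinear magnetic fields of a planar sheet. There is a neighborhood of $\overline\Pi$ such that, for $[v]$ in this neighborhood, the Lopatinskii determinant \eqref{lop} has no zero with $\Im\zeta>0$ in any direction.
\end{theorem}

Theorem \ref{main} also has a consequence for compactly supported perturbations on $\R^3$. Call a solution \emph{causal} if it has the following domain of dependence property for some $\Lambda>0$. Whenever a $C^\infty$ sheet satisfying \eqref{m2} with $\varepsilon=1$ has the same data in a ball $B(x_0,R)$, the two coincide in $\{|x-x_0|+\Lambda t<R\}$ as long as both exist.

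\begin{corollary}\label{cor}
Let $\bar U^\pm$ violate \eqref{stab}, and let $s\in\mathbb N$. There are $C^\infty$ data on $\R^3$, equal to the planar sheet outside a compact set and arbitrarily close to it in $C^s$, which satisfy the magnetic constraints and the compatibility conditions up to order $s$, but which have no causal solution with bounded $\nabla_{x'}^3\psi$ on any time interval.
\end{corollary}

We do not know whether the word ``causal'' can be removed, since uniqueness is not known when \eqref{stab} fails.

\medskip
We now reduce the problem to a fixed domain. Fix a unit vector $\omega\in\R^2$, and consider solutions that depend only on $t$, $x_1$, and $y=\omega\cdot x'$, with constant entropy on each side. Components of vectors are taken in the frame $(e_1,\omega,\omega^\perp)$. We reflect the minus side by $(x_1,v_1,H_1)\mapsto-(x_1,v_1,H_1)$, which preserves \eqref{mhd}. On each side we then put
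$$
x_1=x+\xi(t,x,y),\quad 0<x<L,\qquad J=1+\xi_x,\qquad D_t=\partial_t+v_2\partial_y,
$$
and require, for a constant $H_2^0$,
\begin{equation}\label{ansatz}
v_1=D_t\xi,\qquad H_2=H_2^0/J,\qquad H_1=H_2\xi_y .
\end{equation}
In the variables $(t,x,y)$, the material derivative is $D_t$, the operator $H\cdot\nabla$ is $H_2\partial_y$, and
$$
\nabla\cdot v=\Theta:=J^{-1}D_tJ+\partial_yv_2,\qquad \nabla\cdot H=J^{-1}\partial_y(JH_2)=0 .
$$
The equation for $H_2$ becomes $D_t(JH_2)=0$, and the equation for $H_1$ follows from $[\partial_y,D_t]=(\partial_yv_2)\partial_y$. So both hold automatically. With $P=\rho D_tv_1-H_2\partial_yH_1$, the remaining equations are
\begin{equation}\label{red}
\begin{cases}
q_x+JP=0,\\
\rho D_tv_2-H_2\partial_yH_2+q_y+\xi_yP=0,\\
\rho D_tv_3-H_2\partial_yH_3=0,\\
D_tH_3-H_2\partial_yv_3+H_3\Theta=0,\\
D_tp+\rho c^2\Theta=0 .
\end{cases}
\end{equation}
Conditions \eqref{rh} and the wall conditions hold, with $\psi=\xi^+|_{x=0}$, provided that
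\begin{equation}\label{bc}
q^+=q^-,\quad \xi^++\xi^-=0\quad\text{at }x=0,\qquad\qquad \xi^\pm=0\quad\text{at }x=L<\infty .
\end{equation}
We treat $J$ as a separate unknown. Then $q_x$ and $\xi_x=J-1$ are the only normal derivatives in the system. This is why no normal regularity will be lost.

\section{Linear Instability I: Linearized Problem and Sheared Background}

If the component $v_2$ of a planar sheet is replaced on each side by a function $V(x)$, the result is a stationary solution of \eqref{ansatz}--\eqref{bc} with $\xi=0$. We linearize about it. Denote the perturbations by $\dot q$, $\xi$, and $W=(\dot J,\dot v_2,\dot v_3,\dot H_3)$, take them proportional to $e^{i(\kappa y-\tau t)}$, and put $\tilde\tau=\tau-\kappa V$. The left-hand sides of the last four equations in \eqref{red} become $i$ times
\begin{equation}\label{tang}
\mathcal MW+\mathcal N\dot q:=
\begin{pmatrix}
-\rho\tilde\tau\dot v_2+\kappa H_2^2\dot J+\kappa\dot q\\
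-\rho\tilde\tau\dot v_3-\kappa H_2\dot H_3\\
-\tilde\tau\dot H_3-\kappa H_2\dot v_3+H_3(\kappa\dot v_2-\tilde\tau\dot J)\\
-\tilde\tau(\dot q+H_2^2\dot J-H_3\dot H_3)+\rho c^2(\kappa\dot v_2-\tilde\tau\dot J)
\end{pmatrix}.
\end{equation}
Let $a=|b\cdot\omega|$ and $a_T=ac/c_M$. Let $c_s\le c_f$ be the slow and fast speeds, that is, the nonnegative roots of $\sigma^4=c_M^2(\sigma^2-a_T^2)$. Elimination shows that $\det\mathcal M$ is a nonzero constant times $(\tilde\tau^2-a^2\kappa^2)(\tilde\tau^2-a_T^2\kappa^2)$, and that the vanishing of \eqref{tang} gives $\dot J=-B\dot q$, with $B$ as in \eqref{AB}. We obtain the classical system (cf.\ \cite{AGV})
\begin{equation}\label{ode0}
\dot q'=-\kappa^2A\xi,\qquad \xi'=-B\dot q,
\end{equation}
whose coefficients are evaluated at $\sigma=\tilde\tau/\kappa$:
\begin{equation}\label{AB}
\begin{aligned}
A(\sigma)&=\rho(a^2-\sigma^2),\\
\rho B(\sigma)&=\frac{(\sigma^2-c_s^2)(\sigma^2-c_f^2)}{c_M^2(\sigma^2-a_T^2)(\sigma^2-a^2)}
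=\frac1{c_M^2}+\frac{1-a^2/|b|^2}{a^2-\sigma^2}+\frac{a^2c^4/(|b|^2c_M^4)}{a_T^2-\sigma^2}.
\end{aligned}
\end{equation}
Here $b\ne0$. For $\kappa=0$, read $\kappa^2A=-\rho\tau^2$ and $B=1/(\rho c_M^2)$.

Let $\Im\sigma>0$. If $\pm\Re\sigma>0$, then $\mp\Im A>0$ and $\pm\Im B>0$. If $\Re\sigma=0$, then $A,B>0$. Hence
$$
m=\sqrt{AB}\quad(\Re m>0),\qquad F=A/m=m/B
$$
are holomorphic in the upper half-plane. Moreover, $F(-\bar\sigma)=\overline{F(\sigma)}$, and $\mp\Im F>0$ when $\pm\Re\sigma>0$. For constant $V$, the decaying solution of \eqref{ode0} with $\kappa>0$ is $(\dot q,\kappa\xi)=(F,1)e^{-\kappa mx}$. Thus the Lopatinskii determinant of a planar sheet, as a function of $\zeta=\tau/\kappa$, is
\begin{equation}\label{lop}
\D(\zeta)=F_+(\zeta-V_0^+)+F_-(\zeta-V_0^-),\qquad V_0^\pm=v^\pm\cdot\omega .
\end{equation}

Suppose that $0<a<|b|$. Then $0<a_T<c_s<a<c_f$ and $c_s^2<2a_T^2$. On the \emph{slow band} $a_T<\sigma<c_s$, we have $A>0>B$, and
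$$
\mu(\sigma):=\sqrt{-AB}=\Big(\frac{\sigma^4}{c_M^2(\sigma^2-a_T^2)}-1\Big)^{1/2}
$$
decreases from $\infty$ to $0$, with $\mu'<0$. The functions $m$ and $F$ continue holomorphically across the band and across its mirror image. For $\sigma$ in the band,
\begin{equation}\label{band}
m(\sigma)=i\mu,\qquad F(\pm\sigma)=\mp iA/\mu,\qquad \Re m(\pm\sigma+ih)=|\mu'|h+O(h^2).
\end{equation}
On the interval $(c_s,a)$, both $A$ and $B$ are positive.

The failure of \eqref{stab} is used only in the following lemma. A direction is called rational if it is proportional to a vector in $\mathbb Z^2$.

\begin{lemma}\label{geom}
Let $\bar U^\pm$ violate \eqref{stab}, and let $\varepsilon_1>0$. After possibly exchanging the two sides, there are a planar sheet within distance $\varepsilon_1$ of $\bar U^\pm$, a rational direction $\omega$, and numbers $\zeta_0\in\R$ and $\delta\in(0,\varepsilon_1)$ such that $\sigma_0^\pm:=\pm(\zeta_0-V_0^\pm)$ satisfy
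\begin{enumerate}
\item[(a)] $0<a^\pm<|b^\pm|$, \ $a_T^\pm<\sigma_0^\pm<c_s^\pm$, and $\D(\zeta_0)=0$;
\item[(b)] $c_s^+<\sigma_0^++\delta/4$ and $\sigma_0^++2\delta<a^+$;
\item[(c)] $T_b:=2\mu_+(\sigma_0^+)/\delta\le\min\big(\varepsilon_1,|\mu_-'(\sigma_0^-)|\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. A generic state.} By an arbitrarily small change of the state, we may assume that $b^\pm$ are neither collinear nor orthogonal and that $[v]\notin\overline\Pi$. If the original fields are collinear, this is possible because the new parallelogram is arbitrarily thin. The relation $[q]=0$ is restored by adjusting one density. Put $w(\omega)=V_0^--V_0^+$. Moving $[v]$ off finitely many lines, we also arrange that
\begin{equation}\label{gen}
w\ne c_s^++c_s^-\quad\text{whenever $\omega$ is parallel or orthogonal to $b^+$ or $b^-$.}
\end{equation}
Write $[v]=\ell^+b_T^+-\ell^-b_T^-$. Exchanging the sides if necessary, we have $|\ell^-|>1$. So there is a direction $\omega_*\perp b^+$ at which $w>a_T^-$. By \eqref{band}, condition (a) asks for points $\sigma_0^\pm$ of the two slow bands with
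\begin{equation}\label{match}
\sigma_0^++\sigma_0^-=w,\qquad (\mu_+/A_+)(\sigma_0^+)=(\mu_-/A_-)(\sigma_0^-).
\end{equation}
Since $c_s^+=0$ at $\omega_*$, condition \eqref{gen} leaves two cases.

\emph{Step 2. The case $a_T^-<w<c_s^-$ at $\omega_*$.} Let rational directions $\omega\neq\omega_*$ tend to $\omega_*$, so that $0<a^+\to0$. As $\sigma^+$ runs over its band, $w-\sigma^+$ stays a fixed distance inside the other band, while $\mu_+/A_+$ runs from $\infty$ to $0$. Hence \eqref{match} has a solution. It satisfies $\mu_+(\sigma_0^+)=O((a^+)^2)$, and $|\mu_-'(\sigma_0^-)|$ is bounded below. On the plus side,
$$
c_s-a_T=\frac{c_s^4}{c_M^2(c_s+a_T)}=O(a^3),\qquad a-c_s=\Big(1-\frac c{c_M}\Big)a+O(a^3).
$$
Thus $\delta=(a^+)^{3/2}$ satisfies (b), and $T_b=O((a^+)^{1/2})$ satisfies (c).

\emph{Step 3. The case $w>c_s^-$ at $\omega_*$.} The continuous function $d(\omega)=c_s^++c_s^--w$ is negative at $\omega_*$ and positive where $w=0$. Let $\omega_{**}$ be a boundary point of $\{d>0\}$. By \eqref{gen}, $0<a^\pm<|b^\pm|$ at $\omega_{**}$. Let rational directions with $d>0$ tend to $\omega_{**}$. As $\sigma^+$ runs over $[c_s^+-d,c_s^+]$, the function $\mu_-(w-\sigma^+)$ vanishes at the left end only, and $\mu_+(\sigma^+)$ vanishes at the right end only. So \eqref{match} has a solution with $0<c_s^\pm-\sigma_0^\pm<d$. Since $\mu^2$ has a simple zero at $c_s$, we have $\mu_+(\sigma_0^+)=O(d^{1/2})$ and $|\mu_-'(\sigma_0^-)|\to\infty$. Thus (b) and (c) hold with $\delta=d^{1/4}$.
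\end{proof}

Fix once and for all a smooth nondecreasing function $\chi\le2$ on $[0,\infty)$, equal to $x$ on $[0,1]$ and constant on $[2,\infty)$. Our \emph{background} is the planar sheet of Lemma \ref{geom} with the velocity profiles
\begin{equation}\label{shear}
V^+(x)=V_0^+-\delta\chi(x),\qquad V^-(x)=V_0^- .
\end{equation}

\section{Linear Instability II: Growing Modes and Resolvent Estimates}

In Sections 4, 5, and 8, the background and a number $\beta\in(0,1/20)$ are fixed. Implied constants may depend on them, but never on the frequencies. We write $\|\cdot\|$ for the norm of $L^2(0,L)$, and $q$ for $\dot q$.

For $\kappa>0$, put $\eta=\kappa\xi$ and $\bu=(q,\eta)$. Then \eqref{ode0} reads
\begin{equation}\label{ode}
q'=-\kappa A\eta,\qquad\eta'=-\kappa Bq,\qquad \sigma(x)=\zeta-V(x).
\end{equation}
Let $I$ be a small compact interval centered at $\zeta_0$. We always assume that $\Re\zeta\in I$, and write $h=\Im\zeta$. By Lemma \ref{geom}, $\pm\Re\sigma(x)$ stays in a compact subset of $(a_T^\pm,a^\pm)$ on side $\pm$. It lies in the slow band at $x=0$, and on the plus side it exceeds $c_s^+$ for $x\ge1/4$. Fix $h_1$ so large that
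\begin{equation}\label{coer}
\Re A\gtrsim h^2,\qquad \Re B\gtrsim1\qquad\text{for }h\ge h_1 .
\end{equation}

Call a nonzero solution of \eqref{ode} \emph{admissible} if $\eta(L)=0$, or if it decays when $L=\infty$. For $h>0$ it exists, is unique up to a factor, and can be chosen holomorphic in $\zeta$. Integration gives
\begin{equation}\label{en}
(q\bar\eta)(x)=\kappa\int_x^L\big(A|\eta|^2+\bar B|q|^2\big).
\end{equation}
By \eqref{AB}, it follows that
\begin{equation}\label{pass}
\mp\Im(q\bar\eta)(x)\gtrsim\kappa h\int_x^L|\bu|^2\qquad\text{on side $\pm$, for }0<h\le h_1 .
\end{equation}
Define the reflection coefficient
$$
R(x)=\frac{q-F\eta}{q+F\eta},\qquad F=F(\sigma(x)).
$$
Wherever $\pm\Re\sigma$ stays in a compact subset of the slow band, we have $\mp\Im F\gtrsim1$. Taking the imaginary part of $(q+F\eta)\bar\eta$ and using \eqref{pass}, we find there
\begin{equation}\label{Rb}
|q+F\eta|\gtrsim|\bu|,\qquad |R|\lesssim1 .
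\end{equation}
Let $R_\pm(\zeta)$ and $F_\pm$ denote the values at $x=0$. The determinant of the conditions \eqref{bc} at $x=0$ is
\begin{equation}\label{det}
\begin{gathered}
q^+\eta^-+q^-\eta^+=\frac{(q^++F_+\eta^+)(q^-+F_-\eta^-)}{4F_+F_-}\,\Delta,\\
\Delta:=\D\,(1-R_+R_-)+(F_+-F_-)(R_+-R_-).
\end{gathered}
\end{equation}
The next two lemmas are proved in Section 8.

\begin{lemma}\label{upper}
If $I$ and $h_0>0$ are small enough, then, for all $\kappa\ge1$,
\begin{align*}
&|R_+|\lesssim e^{-\frac23T_b\kappa h}+\kappa^{-1},\qquad |R_-|\lesssim e^{-\frac32T_b\kappa h}&&\text{for }0<h\le h_0,\\
&|R_+|+|R_-|\lesssim\kappa^{-1}&&\text{for }h_0\le h\le h_1.
\end{align*}
\end{lemma}

\begin{lemma}\label{asym}
Let $\kappa=k$ be large, let $\zeta_1$ lie in the middle half of $I$, and put $T_1=2\mu_+(\zeta_1-V_0^+)/\delta$. There is a real number $\vartheta=\vartheta(k,\zeta_1)$ such that, uniformly for complex $|\nu|\le5$,
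$$
R_+\Big(\zeta_1+\frac{\nu+i\beta\log k}{kT_1}\Big)=k^{-\beta}e^{i(\vartheta+\nu)}+O\Big(\frac{\log^2k}{k}\Big).
$$
\end{lemma}

We also need a bound on the multiplicities of the zeros of $\D$. By \eqref{AB},
\begin{equation}\label{F2}
F^2=\frac AB=-\rho^2c_M^2\,\frac{(\sigma^2-a^2)^2(\sigma^2-a_T^2)}{(\sigma^2-c_s^2)(\sigma^2-c_f^2)} .
\end{equation}
Hence $F_+^2-F_-^2$ is a rational function of $\zeta$ whose numerator has degree at most $10$. It is not identically zero, because the four poles of $F_\pm^2$ have mean $V_0^\pm$, and $V_0^+\ne V_0^-$. So every zero of $\D$ has order at most $10$. Let $M\ge1$ be the order of $\zeta_0$, and take $h_0$ so small that $|\D(\zeta)|\asymp|\zeta-\zeta_0|^M$ for $|\zeta-\zeta_0|\le2h_0$.

\begin{theorem}\label{mode}
For every large $k$, problem \eqref{ode}, \eqref{bc} with $\kappa=k$ has a solution for some $\zeta=\zeta_*$ with
\begin{equation}\label{gamma}
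\gamma:=k\Im\zeta_*=\Big(\frac{\beta}{T_b}+o(1)\Big)\log k,\qquad |\Re\zeta_*-\zeta_0|\asymp k^{-\beta/M}.
\end{equation}
The solution can be normalized so that $\eta^+(0)=1$, $\|\bu^\pm\|\lesssim1$, and $\|\bu^\pm\|_{L^\infty}\lesssim k^{1/2}$.
\end{theorem}

\begin{proof}
At $\zeta_0$ we have $F_+-F_-=2F_+\ne0$. Choose a real $\zeta_1$, with $\zeta_1-\zeta_0\asymp k^{-\beta/M}$, at which $|\D|=k^{-\beta}|F_+-F_-|$. Then $T_1\to T_b$. At the points $\zeta$ considered in Lemma \ref{asym}, Lemma \ref{upper} gives $R_-=o(k^{-\beta})$. Therefore
$$
\frac{k^\beta\Delta}{F_+-F_-}=e^{i\vartheta'}+e^{i(\vartheta+\nu)}+o(1)\qquad\text{uniformly for }|\nu|\le5,
$$
with $\vartheta'$ real and independent of $\nu$. The main term has a simple zero $\nu_0\in[-\pi,\pi]$. Rouch\'e's theorem on $|\nu-\nu_0|=1$ gives a zero $\zeta_*$ of $\Delta$, and it satisfies \eqref{gamma}. Since $R_\pm\to0$, we have $|\bu^\pm(0)|\asymp|\eta^\pm(0)|$. The $L^2$ bound now follows from \eqref{pass}, and the $L^\infty$ bound from $|\bu'|\lesssim k|\bu|$.
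\end{proof}

These modes are amplified by $k^{(\beta/T_b+o(1))t}$ in time $t$, and $T_b$ can be made arbitrarily small. Hence no linear estimate with a fixed loss of derivatives holds on a fixed time interval for all backgrounds near $\bar U^\pm$. This conclusion does not use the analyticity of the pressure law.

We turn to the harmonics of the mode. For $\alpha=(\alpha_1,\alpha_2)\in\mathbb N_0^2$ with $N=\alpha_1+\alpha_2\ge1$, put
$$
\kappa_\alpha=(\alpha_1-\alpha_2)k,\qquad \tau_\alpha=\kappa_\alpha\Re\zeta_*+iN\gamma,\qquad\lambda_\alpha=|\tau_\alpha|+|\kappa_\alpha| .
$$
For large $k$ we have $N\le N\gamma\le\lambda_\alpha\lesssim Nk$.

\begin{theorem}\label{res}
Let $k$ be large, $N\ge2$, and $(\tau,\kappa,\lambda)=(\tau_\alpha,\kappa_\alpha,\lambda_\alpha)$. For $f^\pm,g^\pm\in L^2$, the problem
$$
q'+\kappa^2A\xi=f,\qquad \xi'+Bq=g
$$
with conditions \eqref{bc} has a unique solution in $H^1$. With norms summed over the two sides,
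\begin{equation}\label{resest}
N\gamma\|(q,\lambda\xi)\|+(N\gamma)^{1/2}|(q,\lambda\xi)(0)|\lesssim k^{10\beta}\|(f,\lambda g)\| .
\end{equation}
\end{theorem}

\begin{proof}
On each side, the $H^1$ solutions that satisfy the condition at $x=L$ form an affine line. For $L=\infty$, this holds because the system has constant coefficients and no imaginary eigenvalue for $x\ge2$. So \eqref{bc} is a $2\times2$ linear system, and it suffices to prove \eqref{resest}. By conjugation we may assume $\kappa\ge0$. Put $h=N\gamma/\kappa\in(0,\infty]$ and $\Phi=\|(f,\lambda g)\|$.

\emph{Step 1. The case $h\ge h_1$.} Here $\Re(\kappa^2A)\gtrsim\lambda^2$ and $\Re B\gtrsim1$, by \eqref{coer}. Integrate $\Re(q\bar\xi)'$ and add the two sides. The boundary terms cancel by \eqref{bc}, and we obtain $\lambda\|(q,\lambda\xi)\|\lesssim\Phi$. The equations then give $\|(q,\lambda\xi)'\|\lesssim\Phi$, whence $\lambda^{1/2}|(q,\lambda\xi)(0)|\lesssim\Phi$. This implies \eqref{resest}.

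\emph{Step 2. The determinant for $h\le h_1$.} Now $\lambda\asymp\kappa\ge k$ and $\zeta=\Re\zeta_*+ih$. If $h\le h_0$, then $|\D(\zeta)|\gtrsim k^{-\beta}$ by \eqref{gamma}. Since $\kappa h\ge2\gamma$, Lemma \ref{upper} gives $|R_\pm|\le k^{-4\beta/3+o(1)}$.

If $h_0\le h\le h_1$, then $|R_\pm|\lesssim k^{-1}$. The zeros of $\D$ in a thin neighborhood of the segment $\zeta_0+i[0,h_1]$ lie on that segment and have order at most $10$. Therefore $|\D(\zeta)|\gtrsim|\Re\zeta_*-\zeta_0|^{10}\gtrsim k^{-10\beta}$. In both cases,
\begin{equation}\label{Dlow}
|\Delta|\gtrsim k^{-10\beta}.
\end{equation}

\emph{Step 3. The estimate for $h\le h_1$.} On side $\pm$, let $\bu_1$ solve the inhomogeneous equations with the condition at $L$ and with $q(0)=\pm i\eta(0)$. It exists because, by \eqref{pass}, no admissible solution satisfies the latter condition. Identity \eqref{en}, with the source terms included, gives
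$$
\kappa h\|\bu_1\|^2+|\bu_1(0)|^2\lesssim\Phi\|\bu_1\|\lesssim\Phi^2/(\kappa h).
$$
On each side, $\bu_2=\bu-\bu_1$ is a multiple of the admissible solution. By \eqref{Rb}, \eqref{det}, and \eqref{Dlow}, we have $|\bu_2(0)|\lesssim k^{10\beta}|\bu_1(0)|$, the two sides being summed. By \eqref{pass}, $\kappa h\|\bu_2\|^2\lesssim|\bu_2(0)|^2$. Since $\kappa h=N\gamma$, estimate \eqref{resest} follows.
\end{proof}

\section{Nonlinear Instability I: Construction of Exact Solutions}

On each side, let $u=(Y,W)$ be the deviation from the background, where $Y=(\dot q,\xi_t,\xi_y)$. By \eqref{ansatz} and the analyticity of the pressure law, $v$, $H$, $p$, $\rho$, and $c^2$ are analytic functions of $(V,u)$ for small $u$. Hence \eqref{red} can be written as its linearization with the right-hand side
\begin{equation}\label{nl}
G_0(V,u)\partial_tu+G_1(V,u)\partial_yu,\qquad G_j\text{ analytic},\quad G_j(V,0)=0 .
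\end{equation}
The equation $\xi_x=\dot J$ and the conditions \eqref{bc} are linear. We seek
$$
u=\sum_{N\ge1}u_\alpha(x)\,z^{\alpha_1}\bar z^{\alpha_2},\qquad z=e^{ik(y-\zeta_*t)},\qquad |z|=e^{\gamma t},
$$
and similarly for $\xi$. Note that $z^{\alpha_1}\bar z^{\alpha_2}=e^{i(\kappa_\alpha y-\tau_\alpha t)}$. Let $X$ be the space of such series with continuous coefficients and finite norm
$$
\|u\|_X=\sum_\alpha|u_\alpha|_N,\qquad |f|_N:=k^{1/2}N\|f\|+\|f\|_{L^\infty}.
$$
Since $|fg|_{N_1+N_2}\le|f|_{N_1}|g|_{N_2}$, it is a Banach algebra. Write the coefficients of \eqref{nl} as $Nk\,Q(u)_\alpha$. They vanish for $N=1$. A derivative acting on a term of degree $N'\le N$ produces a factor $O(N'k)$. Therefore, for small $u,\tilde u\in X$,
\begin{equation}\label{Q}
\|Q(u)-Q(\tilde u)\|_X\lesssim(\|u\|_X+\|\tilde u\|_X)\|u-\tilde u\|_X .
\end{equation}
Set $K=k^{1+10\beta}$.

\begin{lemma}\label{lin}
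For $N\ge2$, the linearized system at the frequency $(\tau_\alpha,\kappa_\alpha)$, with right-hand side $NkQ_\alpha$ and conditions \eqref{bc}, has a unique solution $u_\alpha=:(\mathcal RQ)_\alpha$. It satisfies
$$
|u_\alpha|_N+k^{1/2}\lambda_\alpha|\xi_\alpha(0)|\lesssim K|Q_\alpha|_N .
$$
\end{lemma}

\begin{proof}
We drop the index $\alpha$. Since $|\Re\zeta_*-V|$ stays away from $a$ and $a_T$, each linear factor of $\det\mathcal M$ has modulus $\gtrsim\lambda$. So $|\mathcal M^{-1}|\lesssim\lambda^{-1}$. The last four equations read
\begin{equation}\label{W}
W=-\mathcal M^{-1}\mathcal Nq-iNk\,\mathcal M^{-1}\tilde Q,
\end{equation}
where $\tilde Q$ consists of the last four components of $Q$. Substituting into $\xi'=\dot J$, we obtain the system of Theorem \ref{res} with $|(f,\lambda g)|\lesssim Nk|Q|$. That theorem and the equations give
$$
\|(q,\lambda\xi)\|\lesssim K\|Q\|,\qquad \|(q,\lambda\xi)'\|\lesssim NkK\|Q\|,\qquad \lambda|\xi(0)|\lesssim N^{1/2}K\|Q\| .
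$$
By interpolation, $\|(q,\lambda\xi)\|_{L^\infty}\lesssim(Nk)^{1/2}K\|Q\|$. Finally, \eqref{W} gives $|W|\lesssim|q|+k|Q|$ pointwise.
\end{proof}

\begin{proposition}\label{exact}
Let $k$ be large, and define $t_1$ by $e^{\gamma t_1}=1/2$. Problem \eqref{ansatz}--\eqref{bc} has a real $C^\infty$ solution for $t\le t_1$, of period $2\pi/k$ in $y$, such that
\begin{equation}\label{der}
|\xi|\lesssim K^{-1}e^{\gamma t},\qquad |\nabla_{t,x,y}^{\,j}u|\le C_jk^jK^{-1}e^{\gamma t}\quad\text{for all }j\ge0 .
\end{equation}
The coefficient of $e^{iky}$ in the Fourier series of $\psi(t_1)$ has modulus $\gtrsim k^{-5/2-10\beta}$.
\end{proposition}

\begin{proof}
\emph{Step 1. Convergence.} Let $u^{(1)}$ be $k^{-1/2}$ times the sum of the mode of Theorem \ref{mode} and its conjugate. Then $\|u^{(1)}\|_X\lesssim1$. Let $\epsilon_0>0$ be small and independent of $k$. By \eqref{Q} and Lemma \ref{lin}, the map
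$$
u\mapsto\epsilon_0K^{-1}u^{(1)}+\mathcal RQ(u)
$$
is a contraction on a ball of radius $O(\epsilon_0/K)$ in $X$. It preserves the reality condition $u_{(\alpha_2,\alpha_1)}=\overline{u_{(\alpha_1,\alpha_2)}}$. Its fixed point solves all the equations coefficient by coefficient, and
$$
k^{3/2}\xi^+_{(1,0)}(0)=\frac{\epsilon_0}K,\qquad \sum_{N\ge2}k^{1/2}\lambda_\alpha|\xi^+_\alpha(0)|\lesssim\frac{\epsilon_0^2}K .
$$
The terms that contribute to $e^{iky}$ have $\lambda_\alpha\ge k$. This proves the last assertion when $\epsilon_0$ is small. The bound on $\xi$ follows from $|\xi_\alpha|\lesssim|u_\alpha|$.

\emph{Step 2. Dependence of $W$ on $Y$.} For $0<\varrho\le1$, let $\mathbb A_\varrho$ be the Banach algebra of series with constant coefficients and norm $\sum|u_\alpha|\varrho^N$. Then $x\mapsto u(x)$ is continuous into $\mathbb A_\varrho$, with norm $O(\epsilon_0/K)$. Estimate \eqref{Q} also holds in $\mathbb A_\varrho$, uniformly in $\varrho$.

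Consider \eqref{W} at a fixed $x$, for all $\alpha$ at once. Its two multipliers are $O(1)$ and $O(k)$. They are holomorphic in $V$, with the same bounds, on a fixed complex neighborhood of the range of $V(x)$. So there is $\epsilon_2>0$, independent of $k$, $\varrho$, and $\epsilon_0$, such that for $\|Y\|_{\mathbb A_\varrho}<\epsilon_2/K$ the right-hand side of \eqref{W} is a contraction in $W$ on a ball of radius $O(\epsilon_2/K)$. Its fixed point $\mathcal W(V,Y)$ is holomorphic. Cauchy's estimates give
\begin{equation}\label{cauchy}
\|\partial_V^iD_Y^l\mathcal W\|\le C_{il}K^{l-1}\qquad\text{for }\|Y\|_{\mathbb A_\varrho}\le\epsilon_2/(2K).
\end{equation}
Taking $\epsilon_0\ll\epsilon_2$, we have $W(x)=\mathcal W(V(x),Y(x))$.

\emph{Step 3. Normal regularity.} The first equation in \eqref{red} and the relation $\xi_x=\dot J$ express $\partial_xY$ as a combination of $\partial_tu$ and $\partial_yu$, with coefficients analytic in $(V,u)$. For fixed $\varrho'<\varrho$, the operators $\partial_t$ and $\partial_y$ map $\mathbb A_\varrho$ to $\mathbb A_{\varrho'}$ with norm $O(k)$. Suppose that
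$$
\sup_x\|\partial_x^iu\|_{\mathbb A_\varrho}\le C_{i,\varrho}\,k^iK^{-1}\qquad\text{for all }\varrho<1\text{ and }i\le j .
$$
Then the same bound holds for $\partial_x^{j+1}Y$. By \eqref{cauchy} and the chain rule, it holds for $\partial_x^{j+1}W$ as well. By induction it holds for all $i$. Take $\varrho=3/4$. Since every term has degree $N\ge1$, the differentiated series converge for $|z|\le1/2$ and satisfy \eqref{der}.
\end{proof}

\section{Nonlinear Instability II: Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $s\ge1$. The parameters are chosen in the following order. First fix $\beta\in(0,1/20)$ with $10\beta<r-5/2$. Next choose $\varepsilon_1\le\beta T/(2s+2)$ so small that the background \eqref{shear} lies within $\varepsilon/2$ of $\bar U^\pm$ in $C^s$. This is possible because $\chi$ is fixed and $\delta<\varepsilon_1$. Finally, let $k\to\infty$ through values with $k\omega\in\mathbb Z^2$.

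Consider the solution of Proposition \ref{exact} on $[t_1-T,t_1]$. By \eqref{der},
$$
\|u\|_{C^1}+\|\xi\|_{C^2}\lesssim k^{-10\beta}\to0 .
$$
So $x\mapsto x+\xi$ is a diffeomorphism, and we obtain a smooth current-vortex sheet in $\Omega$ that satisfies \eqref{m2}. By \eqref{gamma} and $T_b\le\varepsilon_1$,
$$
e^{\gamma(t_1-T)}\le k^{-\beta T/(2T_b)}\le k^{-s-1}.
$$
Hence $\|u\|_{C^s}+\|\xi\|_{C^{s+1}}\to0$ at time $t_1-T$, which gives \eqref{m1} after a translation in time. Lastly,
$$
\|\psi(t_1)\|_{H^r(\T^2)}\gtrsim k^{r-5/2-10\beta}\to\infty,
$$
which gives \eqref{m3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
\emph{Step 1. Localization.} Fix $R>0$, and take the data of one of the above solutions with $L=\infty$. Flatten the front by $x_1\mapsto x_1-\psi$, and use the coordinates $(x_1,y,y^\perp)$. On each side, the field $\mathsf h=(H_N,H_2,H_3)-\bar H$ is divergence free, independent of $y^\perp$, and tangent to $\{x_1=0\}$. Therefore
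$$
\mathsf h=(-\partial_y\phi_1,\ \partial_{x_1}\phi_1-\partial_{y^\perp}\phi_2,\ \partial_y\phi_2),\qquad
\phi_1=\int_0^{x_1}\mathsf h_2,\quad\phi_2=\int_0^y\mathsf h_3 .
$$
Multiply $\phi_1$, $\phi_2$, $\psi$, and the deviations of $(q,v_N,v_2,v_3,S)$ from the planar state by a cutoff that equals $1$ on $B(0,2R)$ and is supported in $B(0,3R)$. The magnetic constraints are preserved.

The compatibility conditions are $[\partial_t^jq]=[\partial_t^jv_N]=0$ at $t=x_1=0$, the time derivatives being computed from the equations and $\psi_t=v_N^+$. They still hold for $j=0$. On $\{x_1=0\}$, normal derivatives enter \eqref{mhd} only through $\partial_{x_1}q$ and $\partial_{x_1}v_N$, and
$$
\partial_tq=-\rho c_M^2\,\partial_{x_1}v_N+\cdots,\qquad \partial_tv_N=-\rho^{-1}(1+|\nabla\psi|^2)\,\partial_{x_1}q+\cdots .
$$
So $\partial_t^j(q,v_N)^+$ is an invertible matrix times $\partial_{x_1}^j(q,v_N)^+$, plus terms with fewer normal derivatives. We can thus restore the conditions successively for $j=1,\dots,s$, by adding terms $x_1^jd_j(x')$, cut off to $x_1<R$, to $(q,v_N)^+$. The functions $d_j$ vanish wherever the first cutoff is locally equal to $0$ or $1$.

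The new data agree with the old ones on $B(0,R)$, and with the planar sheet outside $B(0,5R)$. For fixed $R$ and $n$, they are as close to the planar sheet in $C^n$ as we wish, provided that the old data are close enough in a higher norm.

\emph{Step 2. Superposition.} Take disjoint balls $B(x_n,5R_n)$ in a bounded set, centered on $\{x_1=0\}$. In the $n$th ball, place the localized data of a solution $\psi_n$ defined up to time $T_n=R_n/n$. We require that their deviation from the planar sheet be at most $2^{-n}\varepsilon$ in $C^{n+s}$. Since $\psi_n$ has period $2\pi/k$ and $k$ is arbitrarily large, we may also require that $|\nabla^3\psi_n(T_n)|\ge n$ at some point within $R_n/2$ of $x_n$. The sum of these perturbations is smooth and compatible up to order $s$. For all large $n$, the front of a causal solution would coincide with $\psi_n$ near that point at time $T_n$. Hence its third derivatives would be unbounded.
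\end{proof}

\section{Normal Modes of Planar Sheets: Proof of Theorem \ref{planar}}

Let $[v]$ lie within a small distance $\epsilon$ of $\overline\Pi$. In this section, constants are uniform in $\omega$ and $\epsilon$. Replacing $(\omega,\zeta)$ by $(-\omega,-\bar\zeta)$ if necessary, we have
$$
0\le w=V_0^--V_0^+\le a_T^++a_T^-+\epsilon .
$$
After a Galilean transformation, $V_0^+=0$. Suppose that $\D(\zeta)=0$ with $\Im\zeta>0$.

\medskip
\emph{Step 1. Localization of the zero.} Let $\theta(\sigma)$ be the branch of $\arg(-F(\sigma))$ that equals $\pi$ on the imaginary axis. By \eqref{F2}, it is a bounded harmonic function. Its boundary values satisfy $\theta(-\sigma)=2\pi-\theta(\sigma)$ and are given by
$$
\begin{array}{c|ccccc}
\sigma&(0,a_T)&(a_T,c_s)&(c_s,a)&(a,c_f)&(c_f,\infty)\\ \hline
\theta&\pi&\pi/2&\pi&0&\pi/2
\end{array}
$$
where some of the intervals may be empty. Put $\varphi(\sigma)=\theta_-(\sigma-w)-\theta_+(\sigma)$. Since $w\ge0$, its boundary values lie in $[-\pi,2\pi]$, and they vanish outside a fixed interval. Thus $\varphi>-\pi$ in the upper half-plane, and $\D(\zeta)=0$ forces $\varphi(\zeta)=\pi$. With $E=\{\sigma\in\R:\varphi(\sigma)>\pi\}$, the Poisson formula gives
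\begin{equation}\label{poisson}
\int_E\frac{d\sigma}{|\zeta-\sigma|^2}\gtrsim\frac1{1+|\zeta|^2}.
\end{equation}
In particular, $E$ has positive measure.

By the table, every $\sigma\in E$ satisfies $a_T^+<\sigma<d:=w-a_T^-$, and either $\sigma>a^+$ or $\sigma<w-a^-$. Hence $|E|\le\epsilon$ and $\min_\pm(a^\pm-a_T^\pm)\le\epsilon$. By the symmetry between the sides, we may assume that $a^+=O(\epsilon)$. Then $a^-\gtrsim1$, because the fields are not collinear, and $0<d=O(\epsilon)$. Now \eqref{poisson} yields $|\zeta|=O(\epsilon^{1/2})$.

\medskip
\emph{Step 2. Counting real zeros.} In a small fixed disc $|\sigma|\le r_0$, formula \eqref{F2} shows that $F_-^2(\sigma-w)$ equals $\sigma-d$ times a holomorphic function that is positive on the real axis. Let $a$, $a_T$, and $c_s$ now refer to the plus side. Since $F_+^2=F_-^2$ at $\zeta$, this point is a zero of
$$
f(\sigma)=g(\sigma)(\sigma-d)(\sigma^2-c_s^2)-(\sigma^2-a^2)^2(\sigma^2-a_T^2),
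$$
where $g$ is holomorphic, $|g|\asymp1$, and $g>0$ on the real axis. We have $f=g\sigma^3-\sigma^6+O(\epsilon)$. If $r_0$ and then $\epsilon$ are small, $f$ has exactly three zeros in the disc, and $f(r_0)>0$.

If $a>0$, then $f(-c_s)<0$, $f(-a_T)>0$, and $f(c_s)<0$, so all three zeros are real. If $a=0$, then $0$ is a double zero, and the third zero is real by conjugation symmetry. Both cases contradict $\Im\zeta>0$. \qed

\section{Reflection Estimates: Proofs of Lemmas \ref{upper}--\ref{asym}}

Since $FB=m$ and $A=mF$, system \eqref{ode} gives $(q\pm F\eta)'=\mp\kappa m(q\pm F\eta)\pm F'\eta$, where the prime denotes $d/dx$. Hence
\begin{equation}\label{ric}
R'=2\kappa mR-\phi\,(1-R^2),\qquad \phi=\frac{F'}{2F}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{upper}]
On the plus side, define $\bar x\in(0,1/4)$ by $\mu_+(\sigma_0^++\delta\bar x)=\frac14\mu_+(\sigma_0^+)$. For $I$ small, $\Re\sigma(x)$ stays in a compact subset of the slow band on $[0,\bar x]$. There $R$ is bounded by \eqref{Rb}, and $\phi/m$ is bounded together with its derivative. By \eqref{ric}, the function
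$$
\tilde R=R-\frac{\phi}{2\kappa m}(1+R^2)
$$
satisfies $\tilde R'=2\kappa m\tilde R+O(\kappa^{-1})$. Since $\Re m>0$, integration from $\bar x$ to $0$ gives
$$
|R_+|\lesssim\exp\Big(-2\kappa\int_0^{\bar x}\Re m\,dx\Big)+\kappa^{-1}.
$$
On the minus side $\phi=0$, and $R$ is bounded on $[0,1]$. So $|R_-|\lesssim e^{-2\kappa\Re m_-}$.

For $h_0\le h\le h_1$ we have $\Re m\gtrsim1$, which gives the second assertion. For $h\le h_0$ we use \eqref{band}. At $\Re\zeta=\zeta_0$,
$$
2\int_0^{\bar x}|\mu_+'|\,dx=\tfrac34T_b,\qquad 2|\mu_-'|\ge2T_b,
$$
the latter by Lemma \ref{geom}(c). The first assertion follows when $I$ and $h_0$ are small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{asym}]
We work on the plus side. Let $\zeta$ be the point in the statement, and put $\epsilon=(\zeta-\zeta_1)/\delta=O(k^{-1}\log k)$. Let $\bu$ be the admissible solution for $\zeta$. For the real parameter $\zeta_1$ we have $A,B>0$ on $[1/4,L)$, so there is a real admissible solution $\bu^\circ$. The shear is linear on $[0,1]$, so that changing $\zeta_1$ to $\zeta$ amounts to translating $x$ by $\epsilon$. We compare $\bu$ with $\bu^\circ(\cdot+\epsilon)$. Below, $c_1>0$ denotes a constant that may decrease from line to line.

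\emph{Step 1. Decay beyond the turning point.} We claim that
\begin{equation}\label{decay}
|\bu(\tfrac12)|\lesssim e^{-c_1k}|\bu(0)|,\qquad|\bu^\circ(\tfrac12)|\lesssim e^{-c_1k}|\bu^\circ(0)| .
\end{equation}
For either solution, put $e(x)=\Re(q\bar\eta)$. On $[1/4,L)$ we have $\Re A,\Re B\gtrsim1$. So \eqref{en} gives $e(x)\gtrsim k\int_x^L|\bu|^2$ and $e'\le-c_1ke$. Since $|\bu'|\lesssim k|\bu|$, the first inequality implies $|\bu(\frac12)|^2\lesssim e(\frac12)$. Comparing $e(\frac12)$ with $e(x)$ for $x\in[\frac14,\frac13]$, we get
\begin{equation}\label{agmon}
|\bu(\tfrac12)|^2\lesssim e^{-c_1k}\int_0^{1/2}|\bu|^2 ,
\end{equation}
and the same holds for $\bu^\circ$. For $\bu$, the integral is $\lesssim|\bu(0)|^2$ by \eqref{pass}. For $\bu^\circ=(q,\eta)$, we use $A_\sigma<0<B_\sigma$, which follows from \eqref{AB}. On $[0,1/2]$,
$$
(A\eta^2-Bq^2)'=\delta(A_\sigma\eta^2-B_\sigma q^2)\le-c_1|\bu^\circ|^2 .
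$$
So the integral in \eqref{agmon} is $\lesssim|\bu^\circ(0)|^2+|\bu^\circ(\frac12)|^2$. The last term is absorbed for large $k$, and \eqref{decay} follows.

\emph{Step 2. Translation of the real solution.} The coefficients of \eqref{ode} are rational in $x$ on $[0,1]$. Hence $\bu^\circ$ extends holomorphically to a fixed complex neighborhood of $[0,1/2]$. Let $R^\circ$ be its reflection coefficient near $x=0$. Since $\bu^\circ(0)$ is real and $F$ is imaginary there, $R^\circ(0)=e^{i\vartheta}$ with $\vartheta$ real.

Along the segment $x=\ell\epsilon$, $0\le\ell\le1$, equation \eqref{ric} reads
$$
\frac{dR^\circ}{d\ell}=2k\epsilon m\,R^\circ+O(|\epsilon|)\,(1+|R^\circ|^2),\qquad 2k\epsilon m=i\nu-\beta\log k+O(k|\epsilon|^2).
$$
The real part of $2k\epsilon m$ is negative for large $k$. Thus $|R^\circ|\le2$ on the segment, and Duhamel's formula gives
\begin{equation}\label{Rc}
R^\circ(\epsilon)=k^{-\beta}e^{i(\vartheta+\nu)}+O(k^{-1}\log^2k).
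\end{equation}

\emph{Step 3. Comparison.} The functions $\bu$ and $\bu^\circ(\cdot+\epsilon)$ solve the same trace-free system on $[0,1/2]$, so their Wronskian $\mathsf w$ is constant. By Gronwall's inequality, $|\bu^\circ(x+\epsilon)|$ and $|\bu^\circ(x)|$ differ by a factor of at most $e^{Ck|\epsilon|}\le k^{C'}$. Evaluating $\mathsf w$ at $x=1/2$ and using \eqref{decay}, we find
$$
|\mathsf w|\lesssim e^{-c_1k}|\bu(0)|\,|\bu^\circ(\epsilon)| .
$$
Both reflection coefficients below are formed with the same $F=F_+(\zeta-V_0^+)$, and both are bounded. Therefore
$$
|R_+(\zeta)-R^\circ(\epsilon)|=\frac{2|F|\,|\mathsf w|}{|(q+F\eta)(0)|\,|(q^\circ+F\eta^\circ)(\epsilon)|}\lesssim e^{-c_1k}.
$$
Together with \eqref{Rc}, this proves the lemma.
\end{proof}

\end{document}
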